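\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Glie}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Bm}{\mathfrak{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ch}{\operatorname{ch}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Simple modules of truncations]{Simple modules of truncated shifted quantum affine algebras in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the simple modules in the category $\mathcal{O}$ of truncated shifted quantum affine algebras, for every simple Lie algebra and all truncation parameters. Their highest $l$-weights form a monomial crystal of the unfolded simply-laced type. This crystal is produced by a finite recursion and counted by a formula of Demazure type. The proof is uniform, and it shows that the truncation defined by relations and the one defined by difference operators have the same simple modules in $\mathcal{O}$. As an application, we show that the parametrization by Langlands dual $q$-characters conjectured by Hernandez fails in every non simply-laced type.
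\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Shifted quantum affine algebras were introduced by Finkelberg and Tsymbaliuk \cite{FT} to describe quantized $K$-theoretic Coulomb branches (see \cite{BFN, NW} for these spaces). The representations of these algebras, and of shifted Yangians, now connect $q$-characters, cluster algebras and quiver Hecke algebras \cite{H2, HZ, KLLPW, KTWWY2, VV}.

Let $\Glie$ be a simple Lie algebra. A tuple of polynomials $Z=(Z_i(z))_{i\in I}$ defines quotients of the shifted quantum affine algebras of $\Glie$, called truncations. A truncation has finitely many simple modules in the category $\mathcal{O}$ \cite{H2}. In this paper we determine which modules they are.

For simply-laced types, Kamnitzer, Tingley, Webster, Weekes and Yacobi solved this problem for truncated shifted Yangians: the highest weights form a product of monomial crystals \cite{KTWWY1, KTWWY2}. Gibson then described this product by Demazure operators \cite{G}. The Grothendieck ring in these types is related to Bott-Samelson varieties in \cite{KLLPW}.

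For the other types there are two earlier approaches. Hernandez \cite{H2} treated $sl_2$ and stated a general conjecture in terms of the twisted quantum affine algebra Langlands dual to $\hat\Glie$. He attaches to each root of $Z$ a Laurent polynomial with non-negative coefficients, the Langlands dual $q$-character of a fundamental module, obtained from the interpolating characters of \cite{FH}. The conjecture predicts that the highest $l$-weights are the monomials of the product of these polynomials.

More recently Varagnolo and Vasserot \cite{VV} proved that the integral category $\mathcal{O}$ of the Coulomb branch is a category of modules over a quiver Hecke algebra of the unfolded type. Its Grothendieck group is then a module over the unfolded Lie algebra. They compute this module in some cases, leave it undetermined in general, and propose a combinatorial rule for the highest $l$-weights which they establish in type $B_2$.

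We prove the following, for all $\Glie$ and all $Z$:
\begin{itemize}
\item the highest $l$-weights form an explicit finite set of monomials $\Bm(Z)$ (Theorem \ref{main});
\item the answer is the same for the truncation defined by relations and for its image in difference operators, two algebras which are conjectured in \cite{FT} to coincide (Theorem \ref{main});
\item the simple modules are counted by a product of Demazure operators of the unfolded type (Theorem \ref{count});
\item if $\Glie$ is not simply-laced, the set of highest $l$-weights is not multiplicative in $Z$, so the conjecture of \cite{H2} is false (Theorem \ref{mult}).
\end{itemize}

Our starting point is the treatment of twisted quantum affine algebras in \cite{H1}. There, following \cite{FR, FM}, the image of the $q$-character map is characterized by conditions coming from the rank one subalgebras, and these conditions are matched with those of a simply-laced diagram. We carry out both steps for truncations. Restriction to rank one gives degree bounds on $q$-characters. These bounds involve only the unfolded diagram, and their common solutions are matrix coefficients of a Demazure module. This bounds the number of simple modules from above.

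We then construct that many simple modules from quiver Hecke algebras. The idea of this second step is due to \cite{KTWWY2, VV}. We need only a small part of their equivalences, which we prove directly. The unfolding by residues of spectral parameters appears in \cite{FO, NW, VV}, and the recursion defining $\Bm(Z)$ extends that of \cite{G}. We do not compare $\Bm(Z)$ with the conjectural rule of \cite{VV}.

The paper is organized as follows. Section \ref{back} recalls shifted algebras and truncations. Section \ref{unf} defines the unfolded diagram and the set $\Bm(Z)$. The main results are stated in Section \ref{res}. The rank one conditions are established in Section \ref{rank} and solved in Section \ref{coef}. The modules are constructed in Section \ref{cons}, and the proofs are completed in Section \ref{end}. Section \ref{expl} contains explicit formulas and the counterexamples.

\section{Shifted quantum affine algebras and their truncations}\label{back}

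\subsection{Notation}
Let $C=(C_{i,j})_{i,j\in I}$ be the Cartan matrix of $\Glie$, with $C_{i,j}=\alpha_j(\alpha_i^\vee)$, and let $r$ be the lacing number. Put $d_i=1$ if $\alpha_i$ is short and $d_i=r$ if it is long. We write $i\sim j$ if $C_{i,j}<0$. In this case $C_{i,j}=-\lceil d_j/d_i\rceil$, and we set
$$K_{i,j}=\{C_{i,j}+1,\ C_{i,j}+3,\ \dots,\ -C_{i,j}-1\}.$$
We fix $q\in\CC^*$ which is not a root of unity, and put $q_i=q^{d_i}$.

For $i\in I$ and $a\in\CC^*$, let $\Psi_{i,a}$ be the $I$-tuple of rational functions with $1-az$ at place $i$ and $1$ elsewhere. Let $\mathcal{P}$ be the free abelian group generated by the $\Psi_{i,a}$. We set
$$\Lambda_{i,a}=\Psi_{i,aq_i}\Psi_{i,aq_i^{-1}}\prod_{j\sim i}\prod_{l\in K_{i,j}}\Psi_{j,aq^l}^{-1},\qquad A_{i,a}=\Lambda_{i,aq_i^{-1}}\Lambda_{i,aq_i}^{-1}.$$
The $A_{i,a}$ are the usual root monomials, with their constant terms removed. The $\Lambda_{i,a}$ are multiplicatively independent, because the quantized Cartan matrix has non-zero determinant.

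\subsection{The category $\mathcal{O}$}
For a coweight $\mu$, the shifted quantum affine algebra $\U^\mu$ \cite{FT} is generated by elements $x^\pm_{i,k}$ ($i\in I$, $k\in\ZZ$) and by the coefficients of commuting series $\phi_i^\pm(z)$. The relations are those of Drinfeld, except that $\phi_i^-(z)$ starts in degree $\alpha_i(\mu)$ and the two leading coefficients are only required to be invertible. Multiplying $\phi^\pm_i(z)$ and all $x^+_{i,k}$ by a common constant is an automorphism. Pullbacks of a module by such automorphisms are called its twists.

We use the following results of \cite{H2}. Up to twist, the simple modules in the categories $\mathcal{O}$ of all the $\U^\mu$ are the highest $l$-weight modules $L(\psi)$, $\psi\in\mathcal{P}$, where $\alpha_i(\mu)=\deg\psi_i$. We normalize all $l$-weights to have constant term $1$. Every $l$-weight of $L(\psi)$ is $\psi$ times a product of monomials $A_{i,a}^{-1}$, and $\psi$ has multiplicity one. The $q$-character $\chi_q$ is the generating series of the dimensions of the $l$-weight spaces.

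For $sl_2$, the simple modules are fusion products of Kirillov-Reshetikhin modules and prefundamental modules \cite{H2} (see \cite{HZ} for Yangians). We use this in the following form. Call $c$ a zero (resp.\ a pole) of $\psi$ if $\Psi_c$ has positive (resp.\ negative) exponent in $\psi$.

\begin{thm}\label{sl2}
Let $\Glie=sl_2$ and $\psi\in\mathcal{P}$, and list the poles of $\psi$ with multiplicity. One can attach to some of these poles $c$ a zero $c'\in cq^{-2\ZZ_{>0}}$, using no zero more often than its multiplicity, so that
$$\chi_q(L(\psi))=\psi\prod_{c}\bigl(1+A_c^{-1}+A_c^{-1}A_{cq^{-2}}^{-1}+\cdots\bigr).$$
The sum stops at $A_c^{-1}\cdots A_{c'q^2}^{-1}$ if a zero $c'$ is attached to $c$, and it is infinite otherwise.
\end{thm}

\subsection{Truncations}
Fix $Z=\prod_{\rho\in R}\Psi_{i_\rho,c_\rho}$, where $R$ is a finite index set. Define the coweight $\lambda$ by $\alpha_i(\lambda)=\deg Z_i$, and let $\mu=\lambda-\sum_i a_i\alpha_i^\vee$ with $a_i\in\ZZ_{\geq0}$. There are unique series $T_i(z)$ with constant term $1$, with coefficients in the commutative algebra generated by the $\phi^+_{j,k}$ and the $(\phi^+_{j,0})^{-1}$, such that
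\begin{equation}\label{gklo}
\frac{\phi_i^+(z)}{\phi^+_{i,0}}=Z_i(z)\,\frac{\prod_{j\sim i}\prod_{l\in K_{j,i}}T_j(zq^l)}{T_i(zq_i)\,T_i(zq_i^{-1})}.
\end{equation}
By the Drinfeld relations, $T_j(z)$ commutes with $x^\pm_{i,k}$ for $j\neq i$. If each $T_i(z)$ has eigenvalue $\prod_a(1-az)^{v_{i,a}}$ on an $l$-weight space, then the $l$-weight is
$$Z\Lambda^{-v},\qquad\text{where }\Lambda^{-v}=\prod_{i,a}\Lambda_{i,a}^{-v_{i,a}}.$$

The truncation $\U^\mu_Z$ \cite[\S 8]{FT}, \cite{H2} is defined in two steps. One adjoins to $\U^\mu$ certain roots of the leading coefficients of the $\phi_i^\pm(z)$. One then requires each $T_i(z)$ to be a polynomial of degree $a_i$, and imposes normalizing relations. We shall use only this polynomiality and the next theorem.

Orient the Dynkin diagram. Let $\Sigma$ be a set with $a_i$ elements of type $i$ for each $i$. Consider the algebra of difference operators generated by invertible elements $w_s^{1/2}$, $\tau_s$ ($s\in\Sigma$), localized at the $w_s-q^mw_{s'}$ ($s\neq s'$). The generators commute, except that $\tau_sw_s^{1/2}=q_iw_s^{1/2}\tau_s$ for $s$ of type $i$.

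\begin{thm}[{\cite[Theorem 7.1 and \S 8]{FT}}]\label{ft}
There is a homomorphism $\Phi$ from $\U^\mu_Z$ to this algebra with the following properties. The Cartan generators go to symmetric Laurent polynomials in the $w_s^{1/2}$, and $\Phi(T_i(z))=\prod_{s\text{ of type }i}(1-zw_s)$. Moreover
\begin{align*}
\Phi(x^+_{i,k})&=\sum_{s}M^+_{s,k}\frac{\prod_{i_\rho=i}(w_s-q_ic_\rho)\prod_{j\to i}\prod_{s''}\prod_{l\in K_{j,i}}(w_s-q_iq^lw_{s''})}{\prod_{s'\neq s}(w_s-w_{s'})}\,\tau_s^{-1},\\
\Phi(x^-_{i,k})&=\sum_{s}M^-_{s,k}\frac{\prod_{i\to j}\prod_{s''}\prod_{l\in K_{j,i}}(w_s-q_i^{-1}q^lw_{s''})}{\prod_{s'\neq s}(w_s-w_{s'})}\,\tau_s.
\end{align*}
Here $s,s'$ have type $i$ and $s''$ has type $j$. The $M^\pm_{s,k}$ are constant multiples of Laurent monomials in the $w^{1/2}$, and the sums are invariant under the type-preserving permutations of $\Sigma$.
\end{thm}

Compared with \cite{FT}, we have inverted $z$ and rescaled the variables by powers of $q$. Let $\mathcal{A}^\mu_Z$ be the image of $\Phi$. This is the version of the truncation related to Coulomb branches \cite{FT, VV}. We say that $L(\psi)$ \emph{descends} to $\U^\mu_Z$ (resp.\ to $\mathcal{A}^\mu_Z$) if one of its twists extends to a module over that algebra.

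\section{The unfolded diagram and the monomial crystal}\label{unf}

\subsection{Sites, gaps and colours}
A \emph{black site} is a pair $b=(i,a)\in I\times\CC^*$. Its type is $i$ and its \emph{colour} is $(i,aq_i^{2\ZZ})$. A \emph{configuration} is a finitely supported function $v$ from black sites to $\ZZ_{\geq0}$. We think of it as $v_b$ strands placed at each site $b$.

Multiplying $Z\Lambda^{-v}$ by $A_{i,c}^{-1}$ moves one strand from $(i,cq_i)$ to $(i,cq_i^{-1})$. We call $(i,c)$ the \emph{gap} between these two sites, and we give it their colour. The variables $\Psi_{i,c}$ are regarded as indexed by gaps.

The colours of $(i,a)$ and $(j,a')$ are \emph{adjacent} if $i\sim j$ and $a'/a\in q^{d+2d\ZZ}$, where $d=\min(d_i,d_j)$. Each connected component of the resulting graph $\hat\Delta$ is a simply-laced Dynkin diagram. It is the diagram of $\Glie$ if $r=1$, and otherwise it is given by the table
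$$\begin{array}{c|cccc}\Glie&B_n&C_n&F_4&G_2\\ \hline \text{component of }\hat\Delta&A_{2n-1}&D_{n+1}&E_6&D_4\end{array}$$
The twisted affine algebra obtained by folding this diagram is the Langlands dual of $\hat\Glie$.

The elements $\rho\in R$ are called \emph{red sites}. Each carries one strand and has a colour of its own, also denoted $\rho$. This colour is adjacent only to the colour $\kappa(\rho)$ of the gap $(i_\rho,c_\rho)$.

Choose a group homomorphism $\mathrm{ht}:\CC^*\to\RR$ with $\mathrm{ht}(q)=1$. The height of $(i,a)$ is $\mathrm{ht}(a)$, and the height of $\rho$ is $\mathrm{ht}(c_\rho)$. Fix a total order on all sites which refines the height, smaller sites being drawn on the left. Sites with adjacent colours have different heights.

\begin{lem}\label{gap}
Let $N_{i,c}(v)$ be the number of strands, black or red, which lie between $(i,cq_i^{-1})$ and $(i,cq_i)$ and whose colour is adjacent to that of the gap $(i,c)$. The black sites concerned are the $(j,cq^l)$ with $j\sim i$ and $l\in K_{j,i}$. The exponent of $\Psi_{i,c}$ in $Z\Lambda^{-v}$ is
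$$N_{i,c}(v)-v_{i,cq_i}-v_{i,cq_i^{-1}}.$$
\end{lem}

\begin{proof}
A site $(j,a)$ is concerned exactly when $j\sim i$ and $a=cq^l$, with $l\in d_i+d+2d\ZZ$ and $|l|<d_i$. If $d_i\leq d_j$ this means $l=0$. If $d_i=r>d_j$ it means $l\in\{1-r,3-r,\dots,r-1\}$. In both cases we get $K_{j,i}$. The red sites concerned are those with $(i_\rho,c_\rho)=(i,c)$. The last assertion now follows from the definition of the $\Lambda_{j,a}$.
\end{proof}

\subsection{Definition of $\Bm(Z)$}
Let $\kappa$ be a colour of type $i$, and order its gaps from left to right. For $\psi\in\mathcal{P}$, let $m_c(\psi)$ be the exponent of $\Psi_{i,c}$. Put
$$\varphi_\kappa(\psi)=\max_c\sum_{c'\geq c}m_{c'}(\psi)\ \geq0,$$
where $c,c'$ run over the gaps of colour $\kappa$. If $\varphi_\kappa(\psi)>0$, let $c$ be the rightmost gap where the maximum is attained, and set
$$\tilde f_\kappa\psi=\psi\,\Lambda_{i,cq_i^{-1}}^{-1}.$$
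Otherwise $\tilde f_\kappa\psi$ is undefined. This is a monomial crystal operator in the style of \cite{N, K3}.

Choose a finite union of components of $\hat\Delta$ containing all the $\kappa(\rho)$, and a compact interval containing the heights of the red sites. The corresponding \emph{window} $W$ consists of the red sites and of the black sites with colour in this union and height in this interval. We write $W=\{b_1<\dots<b_n\}$, and we denote by $\kappa_k$ the colour of $b_k$.

\begin{defi}\label{bz}
Put $\Bm_{n+1}=\{1\}$. For $k=n,\dots,1$ define
$$\Bm_k=\begin{cases}\Psi_{i_\rho,c_\rho}\,\Bm_{k+1}&\text{if $b_k=\rho$ is red,}\\ \{\tilde f_{\kappa_k}^{\,m}\psi\mid\psi\in\Bm_{k+1},\ m\geq0\}&\text{if $b_k$ is black,}\end{cases}$$
omitting undefined terms. Set $\Bm_W=\Bm_1$ and $\Bm(Z)=\bigcup_W\Bm_W$.
\end{defi}

Clearly $\Bm_W$ increases with $W$.

\subsection{Example}\label{exb}
Let $\Glie$ be of type $B_2$, with $d_1=2$ and $d_2=1$. Write $i_p$ for $\Psi_{i,q^p}$. The set $\Bm(2_0)$ consists of
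$$2_0,\quad 2_{-2}^{-1}1_01_{-2},\quad 1_{-2}1_{-4}^{-1},\quad 1_01_{-6}^{-1}2_{-2}^{-1}2_{-4},\quad 1_{-4}^{-1}1_{-6}^{-1}2_{-4},\quad 2_{-6}^{-1}.$$
This is the crystal of the six-dimensional module of type $A_3$.

\subsection{Relation with Demazure crystals}\label{dem}
Fix a window $W$. Let $\Gamma$ be the graph formed by the chosen components of $\hat\Delta$ and the red colours. Consider the Kac-Moody algebra of $\Gamma$, with Cartan matrix $(c_{\kappa,\kappa'})$, generators $e_\kappa,f_\kappa,h_\kappa$ and simple roots $\alpha_\kappa$. Let $\nu$ be a weight with $\nu(h_\kappa)=1$ for $\kappa$ red and $\nu(h_\kappa)=0$ for $\kappa$ black. Let $V(\nu)$ be the simple module with highest weight vector $u$, and let $B(\nu)$ be its crystal. Put
$$V_k=\sum_v\CC f_{\kappa_k}^{v_k}\cdots f_{\kappa_n}^{v_n}u\subset V(\nu),\qquad B_k=\{\tilde f_{\kappa_k}^{v_k}\cdots\tilde f_{\kappa_n}^{v_n}u\}\setminus\{0\}\subset B(\nu).$$
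These are a Demazure module and its crystal. The space $V_k$ is finite dimensional and stable under the Borel subalgebra, and
\begin{equation}\label{dcf}
\ch V_k=\sum_{\beta\in B_k}e^{\wt\beta}=D_{\kappa_k}(\ch V_{k+1}),\qquad D_\kappa(e^\xi)=\frac{e^\xi-e^{s_\kappa\xi-\alpha_\kappa}}{1-e^{-\alpha_\kappa}}
\end{equation}
(see \cite{K1, Ku}). The word need not be reduced: a letter which does not increase the Demazure product changes none of the three terms.

Let $B_k^\circ$ be the set of $\beta\in B_k$ such that $\alpha_\rho$ has coefficient $1$ in $\nu-\wt\beta$ for every red $\rho\geq b_k$.

We recall two facts from \cite{K1, K2}. First, $B(\nu)$ embeds in $B(\infty)$, compatibly with the $\varepsilon_\kappa$ and with the $\tilde f_\kappa$ when they are non-zero. The elements of the image satisfy $\varepsilon^*_\kappa\leq\nu(h_\kappa)$. Second, there is a strict embedding
$$B(\infty)\to B(\infty)\otimes\ZZ_{\kappa_1}\otimes\dots\otimes\ZZ_{\kappa_n},$$
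where the $\ZZ_\kappa$ are the elementary crystals. Its coordinates are $v_n=\varepsilon^*_{\kappa_n}(\beta)$, $v_{n-1}=\varepsilon^*_{\kappa_{n-1}}(\tilde e^{*\,v_n}_{\kappa_n}\beta)$, and so on. We say that $\beta$ has \emph{string} $v=(v_1,\dots,v_n)$ if its component in the first factor is the highest element.

For such a $\beta$ put
$$\sigma_l=v_l+\sum_{l'<l}c_{\kappa_l,\kappa_{l'}}v_{l'}.$$
The tensor product rule takes the following form \cite{NZ}. The number $\varepsilon_\kappa(\beta)$ is the maximum of $0$ and of the $\sigma_l$ with $\kappa_l=\kappa$. If one of these $\sigma_l$ attains the maximum, then $\tilde f_\kappa$ adds $1$ to $v_l$ for the largest such $l$.

\begin{prop}\label{bij}
Each $\beta\in B_k^\circ$ has a string $v$, with $v_l=0$ for $l<k$. The map
$$\beta\mapsto\psi(\beta)=\prod_{\rho\geq b_k}\Psi_{i_\rho,c_\rho}\prod_{b_l\text{ black}}\Lambda_{b_l}^{-v_l}$$
is a bijection from $B_k^\circ$ to $\Bm_k$.
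\end{prop}

\begin{proof}
The map is injective because the $\Lambda_b$ are independent. We prove the rest by descending induction on $k$.

Suppose that $b_k=\rho$ is red, and let $\beta\in B^\circ_{k+1}$. Then $\wt\beta(h_\rho)\geq1$, so $\tilde f_\rho\beta\neq0$. As $\sigma_k=0$, the operator $\tilde f_\rho$ changes $v_k$ from $0$ to $1$. Since $B_k^\circ=\tilde f_\rho B_{k+1}^\circ$, the claim follows.

Suppose that $b_k$ is black, of colour $\kappa$. Let $\beta\in B(\nu)$ have a string with $v_l=0$ for $l<k$ and $v_l=1$ at the red sites $b_l>b_k$. Define $\psi=\psi(\beta)$ as above. Sum the formula of Lemma \ref{gap} over the gaps of colour $\kappa$. The sum of all the $m_c(\psi)$ is $\wt\beta(h_\kappa)$. For a site $b_l$ of colour $\kappa$, the sum over the gaps to its left is $-\sigma_l$.

So the sum over the gaps to the right of $b_l$ is $\sigma_l+\wt\beta(h_\kappa)$. For a site to the left of $W$ the corresponding sum is $\wt\beta(h_\kappa)$, and for a site to the right of $W$ it is $0$. Since $\varphi_\kappa(\beta)=\varepsilon_\kappa(\beta)+\wt\beta(h_\kappa)\geq0$, we obtain $\varphi_\kappa(\psi)=\varphi_\kappa(\beta)$.

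Assume this number is positive. As $\sigma_k=v_k\geq0$, the rightmost maximum is attained at a site $b_l\in W$ with $l\geq k$. Hence $\tilde f_\kappa\beta$ has a string of the same form, and $\psi(\tilde f_\kappa\beta)=\tilde f_\kappa\psi$. Since $B_k^\circ$ is obtained from $B_{k+1}^\circ$ by applying powers of $\tilde f_\kappa$, the claim follows.
\end{proof}

\section{Main results}\label{res}

\begin{thm}[Classification]\label{main}
Let $\psi\in\mathcal{P}$, and define $\mu$ by $\alpha_i(\mu)=\deg\psi_i$. The following are equivalent:
\begin{enumerate}
\item[(a)] $L(\psi)$ descends to $\mathcal{A}^\mu_Z$;
\item[(b)] $L(\psi)$ descends to $\U^\mu_Z$;
\item[(c)] every $l$-weight of $L(\psi)$ is of the form $Z\Lambda^{-v}$ for a configuration $v$;
\item[(d)] $\psi\in\Bm(Z)$.
\end{enumerate}
\end{thm}

In (a) and (b) it is part of the condition that $\lambda-\mu$ is a sum of simple coroots.

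Let $\Delta_Z$ be the union of the components of $\hat\Delta$ which contain some $\kappa(\rho)$. Let $\Glie_Z$ be the corresponding semisimple Lie algebra, with fundamental weights $\omega_\kappa$. For $\psi\in\Bm(Z)$ put
$$\wt\psi=\sum_{\kappa\in\Delta_Z}\Bigl(\sum_{c\text{ of colour }\kappa}m_c(\psi)\Bigr)\omega_\kappa.$$
This refines $\mu$: the integer $\alpha_i(\mu)$ is the sum of the coefficients of the $\omega_\kappa$ with $\kappa$ of type $i$.

\begin{thm}[Number of simple modules]\label{count}
Let $W$ be a window whose black colours are those of $\Delta_Z$. Suppose that its sites to the left of all red sites contain, as a subword, a reduced word for the longest element of the Weyl group of $\Glie_Z$. Then $\Bm(Z)=\Bm_W$, and
$$\sum_{\psi\in\Bm(Z)}e^{\wt\psi}=O_1O_2\cdots O_n(1).$$
Here $O_k$ is the Demazure operator $D_{\kappa_k}$ if $b_k$ is black, and the multiplication by $e^{\omega_{\kappa(\rho)}}$ if $b_k=\rho$ is red. This sum is the character of a finite dimensional $\Glie_Z$-module.
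\end{thm}

The right hand side is the character formula for a generalized Demazure module in the sense of \cite{LLM}.

\begin{thm}[Failure of multiplicativity]\label{mult}
We always have $\Bm(Z)\Bm(Z')\subset\Bm(ZZ')$. If $r>1$ and $i$ is the short node adjacent to a long node, the inclusion is strict for $Z=\Psi_{i,1}$ and $Z'=\Psi_{i,q^{-2}}$.
\end{thm}

\section{Restriction to the rank one subalgebras}\label{rank}

\subsection{The spaces $\K_\kappa$}
Fix a window $W$, and let $X_k=X_{b_k}$ be commuting variables. For a vertex $\kappa$ of $\Gamma$, let $k_1<\dots<k_p$ be the indices with $\kappa_k=\kappa$, and put $k_{p+1}=n+1$. We replace the variables of colour $\kappa$ by the partial sums
$$t_a=X_{k_1}+\dots+X_{k_a}\qquad(1\leq a\leq p).$$
For a monomial $X^v$ in the variables of the other colours, set
$$N_a(v)=\delta_{a,p}\,\nu(h_\kappa)-\sum_{k_a<k<k_{a+1}}c_{\kappa,\kappa_k}v_k.$$

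\begin{defi}
$\K_\kappa$ is the space of polynomials in which the coefficient of each $X^v$ has degree at most $N_a(v)$ in $t_a$, for every $a$. We put $\K=\bigcap_\kappa\K_\kappa$. The subspace $\K^\circ\subset\K$ consists of the elements which are homogeneous of degree $1$ in each red variable.
\end{defi}

Let $\mathcal{S}_W$ be the set of the $\psi=Z\Lambda^{-v}$ which satisfy condition (c) of Theorem \ref{main} and for which $v$ is supported in $W$. For $\psi\in\mathcal{S}_W$ put
$$\chi_W(\psi)=\prod_{\rho\in R}X_\rho\sum_{v'\text{ supported in }W}\dim L(\psi)_{Z\Lambda^{-v'}}\,X^{v'}.$$
This is a polynomial, because the number of strands of each colour is the same for all $v'$.

Order monomials lexicographically, comparing the exponents of $X_n$ first, then those of $X_{n-1}$, and so on. Since the $A_{i,c}^{-1}$ move strands to the left, the leading monomial of $\chi_W(\psi)$ is $X^v\prod_\rho X_\rho$. In particular the $\chi_W(\psi)$ are linearly independent.

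\subsection{The degree bounds}

\begin{prop}\label{bounds}
For $\psi\in\mathcal{S}_W$ we have $\chi_W(\psi)\in\K^\circ$.
\end{prop}

\begin{proof}
The condition at a red colour $\rho$ holds because $\nu(h_\rho)=1$.

Fix $i\in I$. The elements $x^\pm_{i,k}$ and $\phi_i^\pm(z)$ satisfy the relations of a shifted algebra of type $sl_2$ with parameter $q_i$. They commute with the $T_j(z)$ for $j\neq i$. So $L(\psi)$ is a direct sum of modules in the category $\mathcal{O}$ of this algebra, indexed by the part $v^0$ of the configuration on the sites of type different from $i$.

Fix $v^0$, supported in $W$. The numbers $N_c=N_{i,c}(v)$ depend only on $v^0$. By Lemma \ref{gap}, the $i$-th component of an $l$-weight in this summand determines its configuration. The $q$-character of the summand is a sum of simple $q$-characters for $sl_2$. Only finitely many of them contribute to $\chi_W(\psi)$, so it suffices to treat one.

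Let $\psi'$ be its highest $l$-weight, and let $v$ be the corresponding configuration on the sites of type $i$. We omit the index $i$. Let $z_c$ and $p_c$ be the multiplicities of $c$ as a zero and as a pole of $\psi'$. Lemma \ref{gap} gives
\begin{equation}\label{zp}
z_c-p_c=N_c-v_{cq_i}-v_{cq_i^{-1}}.
\end{equation}
By Theorem \ref{sl2}, $\psi'A_c^{-p_c}$ is an $l$-weight of this simple module. So condition (c) yields $v_{cq_i}\geq p_c$.

Introduce a variable $X_a$ for every site of type $i$. For a gap $c$, let $t_c=X_{cq_i^{-1}}+X_{cq_i^{-3}}+\cdots$. Then $A_c^{-1}$ corresponds to $X_{cq_i^{-1}}/X_{cq_i}$. The factor of a pole $c$ in Theorem \ref{sl2} becomes $(t_{cq_i^2}-t_{c'})/X_{cq_i}$, where we put $t_{c'}=0$ if no zero is attached to $c$. As $X_{cq_i}=t_{cq_i^2}-t_c$, the character is
$$\prod_{c}(t_{cq_i^2}-t_c)^{v_{cq_i}-p_c}\prod_{\text{poles }c}(t_{cq_i^2}-t_{c'}).$$
This is a polynomial in the $t_c$. By (\ref{zp}), its degree in $t_c$ is at most
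$$(v_{cq_i}-p_c)+(v_{cq_i^{-1}}-p_{cq_i^{-2}})+p_{cq_i^{-2}}+z_c=N_c.$$

Now set $X_a=0$ outside $W$, and consider the gaps of a colour $\kappa$ of type $i$. The variable $t_c$ becomes $0$ for the gaps to the left of $b_{k_1}$. It becomes $t_a$ for the gap between $b_{k_a}$ and $b_{k_{a+1}}$, and $t_p$ for all the gaps to the right of $b_{k_p}$. In the last two cases the sum of the corresponding $N_c$ is the bound in the definition of $\K_\kappa$, the red strands being recorded by the factor $\prod_\rho X_\rho$.
\end{proof}

\section{The $q$-characters are matrix coefficients}\label{coef}

We now solve the rank one conditions. The next result replaces, for truncations, the description of the image of $\chi_q$ in \cite{FM, H1}.

\begin{prop}\label{matrix}
Every element of $\K$ is of the form
$$\bigl\langle\xi,\ \exp(X_1f_{\kappa_1})\cdots\exp(X_nf_{\kappa_n})\,u\bigr\rangle\qquad\text{with }\xi\in V_1^*.$$
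Consequently $\dim\K^\circ\leq|B_1^\circ|$.
\end{prop}

\begin{proof}
Let $\K(k)\subset\CC[X_k,\dots,X_n]$ be the analogue of $\K$ for the word $(\kappa_k,\dots,\kappa_n)$. We prove the corresponding statement, with $\xi\in V_k^*$, by descending induction on $k$. It is trivial for $k=n+1$. Let $\chi\in\K(k)$ and $\kappa=\kappa_k$.

\emph{Step 1: the coefficients of $\chi$, as a polynomial in $X_k$, lie in $\K(k+1)$.} For a colour different from $\kappa$, the bounds do not involve the exponent of $X_k$. For the colour $\kappa$, we have $t_1=X_k$, and each other $t_a$ is $X_k$ plus the corresponding partial sum for the shorter word. Expanding in $X_k$ therefore preserves the bounds.

\emph{Step 2: an induced module.} Let $\mathfrak{h}$ be the Cartan subalgebra and $\mathfrak{l}=\mathfrak{h}+\CC e_\kappa+\CC f_\kappa$. Consider
$$M=U(\mathfrak{l})\otimes_{U(\mathfrak{h}+\CC e_\kappa)}V_{k+1}=\CC[f_\kappa]\otimes V_{k+1}$$
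and the series with coefficients in $M$
$$\Theta=\exp(X_kf_\kappa)\otimes\exp(X_{k+1}f_{\kappa_{k+1}})\cdots\exp(X_nf_{\kappa_n})u.$$
The coefficients of $\Theta$ span $M$. So $\xi\mapsto\langle\xi,\Theta\rangle$ embeds the graded dual of $M$ in the polynomial ring. By Step 1 and the induction hypothesis, $\chi=\langle\xi,\Theta\rangle$ for some $\xi$ in this dual.

Write $\partial_l=\partial/\partial X_l$. We have $f_\kappa\Theta=\partial_k\Theta$. The element $e_\kappa$ kills $u$, commutes with $f_{\kappa'}$ for $\kappa'\neq\kappa$, and satisfies
$$e_\kappa\exp(Xf_\kappa)=\exp(Xf_\kappa)(e_\kappa+Xh_\kappa-X^2f_\kappa).$$
Hence $e_\kappa\Theta=E\Theta$, where
$$E=\sum_{l\geq k,\ \kappa_l=\kappa}\Bigl(X_l\bigl(\nu(h_\kappa)-\sum_{l'>l}c_{\kappa,\kappa_{l'}}X_{l'}\partial_{l'}\bigr)-X_l^2\partial_l\Bigr).$$
We have $\partial_{k_a}=\sum_{a'\geq a}\partial/\partial t_{a'}$ and $X_{k_a}(X_{k_a}+2t_{a-1})=t_a^2-t_{a-1}^2$, with $t_0=0$. So on the coefficient of a monomial $X^v$ in the other colours, the two operators act by
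$$\partial_k=\sum_a\frac{\partial}{\partial t_a},\qquad E=\sum_a\Bigl(N_a(v)\,t_a-t_a^2\frac{\partial}{\partial t_a}\Bigr).$$
Both preserve the finite dimensional space of polynomials of degree at most $N_a(v)$ in each $t_a$. So does $\mathfrak{h}$, which acts by Euler operators. As $\chi\in\K_\kappa$, the functional $\xi$ generates a finite dimensional $\mathfrak{l}$-module. In other words, $\xi$ factors through a finite dimensional quotient of $M$.

\emph{Step 3: the largest finite dimensional quotient $Q$ of $M$ is $V_k$.} We recall the standard argument \cite{J}. The dual of $Q$ is the space of sections of the homogeneous bundle on $\mathbb{P}^1$ with fibre $V_{k+1}^*$. This bundle is a quotient of the trivial bundle with fibre $V_k^*$, because $V_k$ is a finite dimensional $\mathfrak{l}$-module containing $V_{k+1}$. So its $H^1$ vanishes, and $\ch Q=D_\kappa(\ch V_{k+1})$. This is $\ch V_k$ by (\ref{dcf}). Since $Q$ surjects onto $V_k$, they are equal. This completes the induction.

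For $\chi\in\K^\circ$ we may take $\xi$ supported on the weights $\nu-\gamma$ such that each $\alpha_\rho$ has coefficient $1$ in $\gamma$. By (\ref{dcf}), the sum of these weight spaces of $V_1$ has dimension $|B_1^\circ|$.
\end{proof}

\section{Construction of the modules}\label{cons}

Fix a window $W$ and $\beta\in B_1^\circ$. Put $\gamma=\nu-\wt\beta=\sum_\kappa\gamma_\kappa\alpha_\kappa$. Let $\Sigma$ be a set of strands, with $\gamma_\kappa$ strands of each black colour $\kappa$. In this section we consider only configurations with these numbers of strands, but we do not require them to be supported in $W$.

\subsection{Quiver Hecke algebras}
Orient the black edges of $\Gamma$ like the Dynkin diagram of $\Glie$, and the other edges from red to black. Let $H$ be the quiver Hecke algebra of $\Gamma$ of weight $\gamma$ \cite{KL, Ro}. It is a graded algebra generated by idempotents indexed by words, by dots and by crossings.

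It acts faithfully on a sum of polynomial rings, one for each word, with one variable $y_s$ for each strand. A dot acts by multiplication. A crossing of two strands of the same colour acts by a divided difference. Suppose a strand $s$ crosses, from left to right, a strand $s'$ of another colour. This crossing acts by $\pm(y_s-y_{s'})$ if there is an arrow from the colour of $s'$ to that of $s$, and by $1$ otherwise.

Each red colour occurs once in $\gamma$. So the dots on red strands are central of positive degree, and they kill the simple graded modules. From now on we divide $H$ by these dots and put $y_\rho=0$. The action remains faithful, by the usual argument. Indeed, the element of the standard basis attached to a permutation acts, modulo shorter permutations, by that permutation times a product of factors $\pm(y_s-y_{s'})^{\pm1}$. None of these factors involves two red strands, so none vanishes.

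A configuration $v$ defines a word $\mathbf{i}_v$, by reading the colours of all strands from left to right. Let $\mathfrak{S}_v=\prod_b\mathfrak{S}_{v_b}$. Let $\mathsf{e}_v\in H$ be the nil-Hecke idempotent which projects the polynomials attached to $\mathbf{i}_v$ onto their $\mathfrak{S}_v$-invariants. For a module $S$, we have $\mathsf{e}_vS\neq0$ if and only if the word $\mathbf{i}_v$ occurs in $S$.

Let $\hat H_{v',v}$ be the completion of $\mathsf{e}_{v'}H\mathsf{e}_v$ for the grading. It embeds in the space of linear maps $\mathcal{V}_v\to\mathcal{V}_{v'}$, where $\mathcal{V}_v=\CC[[y]]^{\mathfrak{S}_v}$.

\subsection{Action of the truncation}
A \emph{placement} $\mathbf{p}$ assigns to each $s\in\Sigma$ a site of its colour. We identify $\mathcal{V}=\bigoplus_v\mathcal{V}_v$ with the space of finitely supported functions from placements to $\CC[[y]]$ which are equivariant under the colour-preserving permutations of $\Sigma$.

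The difference operators act on all functions from placements to the fraction field of $\CC[[y]]$, as follows. At a placement with $\mathbf{p}(s)=(i,a)$, the element $w_s^{1/2}$ acts by $a^{1/2}e^{y_s/2}$. Here the square roots are chosen so that $(aq_i^2)^{1/2}=q_ia^{1/2}$. The value of $\tau_sF$ at $\mathbf{p}$ is the value of $F$ at the placement where $s$ is moved to $(i,aq_i^2)$.

\begin{lem}\label{act}
The algebra $\mathcal{A}^\mu_Z$ preserves $\mathcal{V}$, and it acts by column-finite matrices with entries in the $\hat H_{v',v}$. The Cartan generators act by diagonal matrices. The entry $(v',v)$ of $x^+_{i,k}$ (resp.\ $x^-_{i,k}$) vanishes unless $v'$ is obtained from $v$ by moving one strand of type $i$ to the next site of its colour on the right (resp.\ left).
\end{lem}

\begin{proof}
The Cartan generators act on $\mathcal{V}_v$ by invariant power series, so they are given by dots.

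Consider $x^+_{i,k}$ and a placement $\mathbf{p}$ with configuration $v'$. A factor $w_s-q^mw_{s'}$ in Theorem \ref{ft} is a unit in $\CC[[y]]$, unless its constant term vanishes. In that case it is a unit times $y_s-y_{s'}$. In the denominator this happens when $s$ and $s'$ occupy the same site. In the numerator, by Lemma \ref{gap}, it happens once for each strand $s'$, black or red, which $s$ has just crossed and whose colour has an arrow to that of $s$.

So the entry which moves a strand from a site $b$ to the next site $b^+$ of its colour sends $F$ to the function with value
$$\sum_{\mathbf{p}(s)=b^+}g_s\,\frac{\prod_{s'\text{ crossed},\ s'\to s}(y_s-y_{s'})}{\prod_{s'\neq s,\ \mathbf{p}(s')=b^+}(y_s-y_{s'})}\,F(\mathbf{p}_s).$$
Here $\mathbf{p}_s$ is $\mathbf{p}$ with $s$ moved back to $b$, and the $g_s\in\CC[[y]]$ form an equivariant family.

Up to sign, this operator is the following element of $\hat H_{v',v}$. Move the last strand at $b$ across the strands lying between $b$ and $b^+$. These have other colours, and the crossings produce the numerator. Then multiply by $g_s$. Finally cross the $m-1$ strands already at $b^+$. For a series $G$ symmetric in its last $m-1$ variables, the corresponding product of $m-1$ divided differences gives
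$$\pm\sum_{l=1}^m\frac{G(y_l;y_1,\dots,\widehat{y_l},\dots,y_m)}{\prod_{l'\neq l}(y_l-y_{l'})},$$
which is the required sum.

The argument for $x^-_{i,k}$ is the same. When $s$ moves to the left across $s'$, the strand $s'$ crosses $s$ from left to right. The crossing therefore produces a factor exactly when $s\to s'$, in agreement with Theorem \ref{ft}.
\end{proof}

The matrix entries are unique, by faithfulness. Elements of large degree of $H$ kill any given finite dimensional graded module $S$. Hence $\bigoplus_v\mathsf{e}_vS$ is an $\mathcal{A}^\mu_Z$-module. The dots are nilpotent on $S$, so by (\ref{gklo}) the subspace $\mathsf{e}_vS$ has $l$-weight $Z\Lambda^{-v}$.

\subsection{Highest $l$-weight vectors}

\begin{prop}\label{exist}
For $\beta\in B_1^\circ$, the module $L(\psi(\beta))$ descends to $\mathcal{A}^\mu_Z$.
\end{prop}

\begin{proof}
We use the realization of $B(\infty)$ by simple modules $S(\beta)$ over quiver Hecke algebras \cite{KL, LV}. We normalize it so that $m=\varepsilon^*_\kappa(\beta)$ is the largest integer for which a word of $S(\beta)$ ends with $\kappa^m$. The words ending with $\kappa^m$ are then exactly the words of $S(\tilde e^{*\,m}_\kappa\beta)$ followed by $\kappa^m$.

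Let $S=S(\beta)$, and let $v$ be the string of $\beta$ given by Proposition \ref{bij}. Its red entries are $1$, so we may view it as a configuration. Apply the above property successively to $\kappa_n,\dots,\kappa_1$. We find that $\mathbf{i}_v$ occurs in $S$, and that no lexicographically larger configuration supported in $W$ gives a word of $S$. Moreover $\varepsilon^*_\kappa(\beta)\leq\nu(h_\kappa)=0$ for $\kappa$ black. So no word of $S$ ends with a black letter, and no configuration occurring in $S$ has a strand to the right of $W$.

Moving a strand of $v$ to the right gives one of these two excluded kinds of configuration. By Lemma \ref{act}, all the $x^+_{i,k}$ kill the non-zero finite dimensional space $\mathsf{e}_vS$. A common eigenvector of the Cartan generators in this space generates a highest $l$-weight module over $\mathcal{A}^\mu_Z$. Its simple quotient is a twist of $L(Z\Lambda^{-v})=L(\psi(\beta))$.
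\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{count}}\label{end}

\subsection{Proof of Theorem \ref{main}}
The implication (a)$\Rightarrow$(b) is clear. The implication (b)$\Rightarrow$(c) follows from (\ref{gklo}), because the eigenvalues of the $T_i(z)$ are then polynomials. Propositions \ref{bij} and \ref{exist} give (d)$\Rightarrow$(a).

In particular $\Bm_W\subset\mathcal{S}_W$ for every window $W$. The polynomials $\chi_W(\psi)$ are linearly independent. So Propositions \ref{bounds}, \ref{matrix} and \ref{bij} give
$$|\mathcal{S}_W|\leq\dim\K^\circ\leq|B_1^\circ|=|\Bm_W|.$$
Hence $\mathcal{S}_W=\Bm_W$. Any $\psi$ satisfying (c) belongs to $\mathcal{S}_W$ for some $W$. This proves (c)$\Rightarrow$(d). \qed

As all the inequalities are equalities, we also obtain:

\begin{cor}\label{basis}
The polynomials $\chi_W(\psi)$, $\psi\in\Bm_W$, form a basis of $\K^\circ$. The leading monomials of the non-zero elements of $\K^\circ$ are exactly the $X^v\prod_\rho X_\rho$ with $Z\Lambda^{-v}\in\Bm_W$.
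\end{cor}

\subsection{Proof of Theorem \ref{count}}
Restrict the weights of the Kac-Moody algebra of $\Gamma$ to the black coroots. Then $\nu$ becomes $0$, the weight $-\alpha_\rho$ becomes $\omega_{\kappa(\rho)}$, and $\wt\beta$ becomes $\wt\psi(\beta)$.

If $b_k=\rho$ is red, then $B_k^\circ=\tilde f_\rho B^\circ_{k+1}$, so the character is multiplied by $e^{\omega_{\kappa(\rho)}}$. If $b_k$ is black, then $D_{\kappa_k}$ does not change the coefficients of the red roots. So (\ref{dcf}) gives $\ch B_k^\circ=D_{\kappa_k}(\ch B_{k+1}^\circ)$. By Proposition \ref{bij}, the character of $\Bm_W$ is $O_1\cdots O_n(1)$.

Adding sites to the right of all red sites, or in other components of $\hat\Delta$, does not change $\Bm_W$, because the new operators $\tilde f_\kappa$ are undefined on the monomials concerned. Under the hypothesis of the theorem, the operators to the left of all red sites multiply to $D_{w_0}$, and $D_\kappa D_{w_0}=D_{w_0}$. So adding sites on the left does not change $|\Bm_W|$ either. Hence $\Bm(Z)=\Bm_W$.

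For the same reason, the sum of the weight spaces of $V_1$ corresponding to $B_1^\circ$ is stable under the black $f_\kappa$. It is also stable under the black $e_\kappa$. So it is a $\Glie_Z$-module with the required character. \qed

\section{Explicit formulas and the Langlands dual parametrization}\label{expl}

\subsection{Fundamental truncations}
For $Z=\Psi_{i,c}$, Theorem \ref{count} gives the character of the fundamental $\Glie_Z$-module of highest weight $\omega_{\kappa(\rho)}$. The number of simple modules, up to twist and summed over all $\mu$, is therefore:
\begin{itemize}
\item type $B_n$: $\binom{2n}{i}$ for $1\leq i\leq n$, where $n$ is the short node;
\item type $C_n$: $\binom{2n+2}{i}$ for $i<n$, and $2^n$ for the long node $n$;
\item type $F_4$: $27$, $351$, $2925$, $78$, starting from the long end of the diagram;
\item type $G_2$: $8$ for the long node and $28$ for the short node.
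\end{itemize}
In the last two cases, these are the numbers of distinct monomials in the twisted $q$-characters of the fundamental modules of types $E_6^{(2)}$ and $D_4^{(3)}$ computed in \cite{H1}.

\subsection{Proof of Theorem \ref{mult}}
Let $\psi\in\Bm(Z)$ and $\psi'\in\Bm(Z')$. Choose a window $W$ for $ZZ'$ which contains the supports of both configurations. For black colours the bounds $N_a(v)$ are additive in $v$. So $\chi_W(\psi)\chi_W(\psi')$ belongs to the space $\K^\circ$ attached to $ZZ'$. Its leading monomial is the one corresponding to $\psi\psi'$. By Corollary \ref{basis}, $\psi\psi'\in\Bm(ZZ')$.

Now let $i\sim j$ with $d_i=1$ and $d_j=r>1$. Put $Z=\Psi_{i,1}$ and $Z'=\Psi_{i,q^{-2}}$. Let $\kappa$ be the colour of the site $(i,q^{-1})$, which lies between the two red sites. Applying $\tilde f_\kappa$ once at this site and then multiplying by $Z'$, we obtain
$$ZZ'\Lambda_{i,q^{-1}}^{-1}=\prod_{j'\sim i}\prod_{l\in K_{i,j'}}\Psi_{j',q^{l-1}}.$$
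Let $\kappa'$ be the colour of the gap $(j,q^{-r})$. In this monomial, $\Psi_{j,q^{-r}}$ is the only variable of colour $\kappa'$. So $\tilde f_{\kappa'}$ multiplies it by $\Lambda_{j,q^{-2r}}^{-1}$. In the result, $\Psi_{i,q^{-2r}}$ is the only variable of colour $\kappa$, and its exponent is $1$. Applying $\tilde f_\kappa$, we get
$$\psi=ZZ'\,\Lambda_{i,q^{-1}}^{-1}\Lambda_{j,q^{-2r}}^{-1}\Lambda_{i,q^{-2r-1}}^{-1}\in\Bm(ZZ').$$

Suppose that $\psi=\psi_1\psi_2$ with $\psi_1\in\Bm(Z)$ and $\psi_2\in\Bm(Z')$. The configuration of $\psi$ is then the sum of those of $\psi_1$ and $\psi_2$. By Definition \ref{bz}, every element of $\Bm(Z')$ other than $Z'$ has a strand at $(i,q^{-3})$. As $r>1$, the monomial $\psi$ has no such strand. So $\psi_2=Z'$, and $\psi_1$ has weight $\omega_\kappa-2\alpha_\kappa-\alpha_{\kappa'}$.

The image of this weight under $s_\kappa$ is $\omega_\kappa-\alpha_{\kappa'}$, which is not a weight of the fundamental module of highest weight $\omega_\kappa$. This contradicts Theorem \ref{count} for $Z$. \qed

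\subsection{The conjecture of \cite{H2}}
The set predicted in \cite{H2} is the set of monomials of a product of Laurent polynomials with non-negative coefficients, one for each root of $Z$. So the conjecture would imply $\Bm(ZZ')=\Bm(Z)\Bm(Z')$ for all $Z$ and $Z'$. By Theorem \ref{mult} it fails in each of the types $B_n$, $C_n$, $F_4$ and $G_2$. This argument does not depend on the values of the individual factors.

For example, take type $B_2$ with the notation of Section \ref{exb}. Theorem \ref{count} for the parameter $2_02_{-2}$ gives the sum of the characters of the $sl_4$-modules of highest weights $2\omega_2$ and $\omega_1+\omega_3$. So there are $20+15=35$ simple modules. The $36$ products of an element of $\Bm(2_0)$ by an element of $\Bm(2_{-2})$ give only $32$ distinct monomials. One of the three missing modules is $L(1_01_{-4}2_{-6}^{-1})$.

One half of the conjecture asserts that each predicted monomial does give a module of the truncation. By the inclusion in Theorem \ref{mult}, this half reduces to showing that the monomials of each fundamental Langlands dual $q$-character lie in the corresponding set $\Bm(\Psi_{i,c})$. We have not proved this last statement, and the classification does not depend on it.

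\end{document}
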